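\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\newcommand{\R}{\mathbf R}
\newcommand{\tu}{\tilde u}
\newcommand{\ou}{\overline u}
\newcommand{\oU}{\overline U}

\begin{document}
\title{Joinings of H\"older time-changes of unipotent flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the ergodic joinings of any finite number of time-changes of unipotent flows on quotients of semisimple Lie groups by irreducible lattices, cocompact or not. The time-changes need only be H\"older with exponent $\alpha>1/2$. Every such joining is a product of joinings that come from common finite covers on which the time-changes are cohomologous. For every $\alpha<1/2$ the classification fails, already for horocycle flows.
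\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main results}
This paper extends Ratner's joinings theorem to time-changes of unipotent flows. The setting is as follows:
\begin{itemize}
\item $G$ is a connected semisimple Lie group with finite center and no compact factors, and $\Gamma\subset G$ is an irreducible lattice;
\item $X=G/\Gamma$ carries the Haar probability measure $m$ and a nontrivial unipotent flow $u^t=\exp(tU)$;
\item $\tau>0$ is uniformly $\alpha$-H\"older on $X$, with $\tau$ and $1/\tau$ bounded and $m(\tau)=1$;
\item $\tu^t$ is the flow along the orbits of $u^t$ with speed $1/\tau$. It preserves $d\mu=\tau\,dm$.
\end{itemize}
We call such a flow an \emph{$\alpha$-time-change}. A \emph{joining} of finitely many flows is an invariant probability measure for their product with the given marginals. Two flows are \emph{disjoint} if the product measure is their only joining.

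Ratner classified the joinings of unipotent flows \cite{R83,R90} and those of $C^1$ time-changes of horocycle flows \cite{R87}. Dong, Kanigowski and Wei \cite{DKW} proved that time-changes of horocycle flows are disjoint from many unipotent flows. Tang \cite{T} studied joinings of a homogeneous unipotent flow on $SO(n,1)/\Gamma$ with a $C^1$ time-change $\tau$ of another unipotent flow. He showed that a nontrivial joining makes $\tau$ jointly cohomologous to $1$, under two hypotheses: the highest $\mathfrak{sl}_2$-weights are at most $2$, and $\tau\circ c-\tau$ has an integrable transfer function for the centralizer elements $c$ of positive weight. Isomorphisms and factor maps between time-changes were later studied by Artigiani, Flaminio and Ravotti \cite{AFR}, Lindenstrauss and Wei \cite{LW}, and Nguyen and Wei \cite{NW}. These results concern graph joinings.

As noted in \cite{T}, the obstacle for general joinings is that $\tu^t$ is not known to have Ratner's H-property. We prove that the main consequence of that property holds nevertheless. This is the analogue, for flows, of \cite[Theorem 1.1]{T}.

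\begin{thm}[Compact extension]\label{A}
Let $\tu^t$ be an $\alpha$-time-change with $\alpha>1/2$. Let $\rho=\int\rho_y\,d\nu(y)$ be an ergodic joining of $\tu^t$ with an arbitrary ergodic flow on a standard probability space $(Y,\nu)$. If $\rho\ne\mu\times\nu$, there is $n$ such that almost every $\rho_y$ is carried by $n$ orbits of the centralizer $C_G(U)$, each of mass $1/n$. Moreover, $\rho$ is a compact group extension of an $n$-point extension of $Y$.
\end{thm}

Now let $\tu_i^t$, $i\in I$, be finitely many time-changes on spaces $X_i=G_i/\Gamma_i$.

\begin{defn}
A joining of these flows is \emph{algebraic} if it arises in the following way. There are a unipotent flow $u^t$ on a space $Z$ of the same kind, finite affine covers $\pi_i:Z\to X_i$ taking $u^t$ to $u_i^t$, an index $i_0$, and measurable functions $\beta_i$ on $Z$ with
\begin{equation}\label{coh}
\int_0^s(\tau_{i_0}\circ\pi_{i_0}-\tau_i\circ\pi_i)(u^\sigma\zeta)\,d\sigma=\beta_i(u^s\zeta)-\beta_i(\zeta).
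\end{equation}
The joining is the image of $(\tau_{i_0}\circ\pi_{i_0})\,m_Z$ under $\zeta\mapsto(\tu_i^{\beta_i(\zeta)}\pi_i\zeta)_{i\in I}$.
\end{defn}

\begin{thm}[Classification of joinings]\label{B}
Let $\tu_1^t,\dots,\tu_k^t$ be $\alpha$-time-changes with $\alpha>1/2$. Their ergodic joinings are exactly the products $\prod_I\rho_I$, where $I$ runs over a partition of $\{1,\dots,k\}$ and each $\rho_I$ is algebraic.
\end{thm}

\begin{cor}[Cohomological criterion]\label{C}
Two such flows fail to be disjoint if and only if the underlying unipotent flows have a common finite cover on which $\tau_1$ and $\tau_2$ are measurably cohomologous. In that case $\mathfrak g_1\cong\mathfrak g_2$, and if $\tau_1\equiv1$, then $\tau_2$ is measurably cohomologous to $1$ on $X_2$.
\end{cor}

Thus Tang's criterion holds without either of his two hypotheses, for all groups as above, and with both flows time-changed. The regularity assumption is weaker than that of \cite{R87} even for horocycle flows. The threshold $1/2$ cannot be lowered.

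\begin{thm}[Sharpness]\label{D}
Let $\alpha<1/2$, $\lambda>0$, and let $\Gamma\subset PSL_2(\R)$ be a cocompact lattice. Some $\alpha$-time-change of the horocycle flow on $PSL_2(\R)/\Gamma$ has the eigenvalue $\lambda$.
\end{thm}

Two flows with a common nonzero eigenvalue are not disjoint, so non-commensurable lattices give counterexamples to Theorem \ref{B} when $\alpha<1/2$.

\begin{rem}
We do not settle the endpoint $\alpha=1/2$, and we do not claim that $1/2$ is the threshold for each individual group.
\end{rem}

\subsection{Structure of the paper}
Section \ref{s2} collects standard facts. In Section \ref{s3} we show that for $\alpha>1/2$ a time-change shears like the homogeneous flow in the $\mathfrak{sl}_2$-directions. In the other directions, nearby orbits may suddenly acquire a large lag along the flow. In Section \ref{s4} we show that a large lag makes the two orbits independent; this replaces the H-property. In Section \ref{s5} we derive extra invariance of joinings and prove Theorem \ref{A}. The remaining results are proved in Section \ref{s6}.

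Several ideas are borrowed. The drift argument is due to Ratner \cite{R83} and Witte \cite{W}, and mixing by shearing to Marcus \cite{M}. Lemma \ref{basic} is a variant of Ratner's basic lemma \cite{R86}; compare \cite{T,AFR}. Renormalization by the diagonal flow also comes from \cite{R86}. The use of the opposite unipotent direction in Proposition \ref{normal} follows \cite{LW}, where a spectral gap is also used to control non-integrable displacements. The counting in Lemma \ref{descent} is modelled on the symmetry argument of Green and Tao \cite{GT}.

\section{Preliminaries}\label{s2}
\subsection{Definitions}
We use a right invariant metric on $G$ and the quotient metric on $X$. Put $d=\dim G$ and $\|g\|=\|\Ad g\|$, so that $\|g^{-1}\|\asymp\|g\|$. The Lebesgue measure of $J\subset\R$ is $|J|$. Except in Section \ref{sharp}, we assume $1/2<\alpha<1$.

Complete $U$ to an $\mathfrak{sl}_2$-triple with $[A,U]=U$, $[A,\oU]=-\oU$, $[U,\oU]=2A$. Let $a^\epsilon=\exp(\epsilon A)$ and $\ou^r=\exp(r\oU)$, and let $G_0$ be the subgroup generated by the triple. For $p=\ou^ra^\epsilon$ and $rs>-1$,
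\begin{equation}\label{mob}
u^sp=p_su^{s'},\qquad p_s=\ou^{r/(1+rs)}a^{\epsilon+2\log(1+rs)},\qquad s'=\frac{e^{-\epsilon}s}{1+rs}.
\end{equation}

We use the following facts.
\begin{itemize}
\item[(F1)] \emph{Effective mixing} (\cite{KM,KS} and smoothing). There is $\kappa_0>0$ such that
\[|m((f\circ g)f')-m(f)m(f')|\ll\|g\|^{-\kappa_0}\|f\|_{C^{1/2}}\|f'\|_{C^{1/2}}.\]
In particular, unbounded subgroups of $G$ are ergodic. A tensor power of $L^2_0(X)$ is tempered for $G_0$, so $G_0$ has no almost invariant vectors in $L^2_0(X)$.
\item[(F2)] \emph{Ratner's theorem} \cite{R91}. An ergodic probability measure of a unipotent flow is the invariant measure on a closed orbit of a connected subgroup containing the flow.
\item[(F3)] \emph{Remez inequality.} If $q$ is a polynomial of degree at most $n$ and $J$ is a subset of an interval $I$, then $\sup_I|q|\ll_n(|I|/|J|)^n\sup_J|q|$.
\item[(F4)] \emph{Covering lemma.} If $J\subset[-L,L]$, the points $t\in J$ with $|J\cap[t,t+\ell]|<c\ell$ for some $\ell\le L$ form a set of measure at most $6cL$.
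\end{itemize}

\subsection{$\mathfrak{sl}_2$-weight decomposition}
Weights are eigenvalues of $A$, so $U$ has weight $1$. Write $\mathfrak g=\mathfrak{sl}_2\oplus V^\perp$ as a $G_0$-module, and let $\mathfrak c^+$ be the positive weight part of $C_{\mathfrak g}(U)$. The group $G_0$ also acts on $\End\mathfrak g$ by conjugation. We denote by $\End_+$ the sum of its positive weight spaces, and by $\pi$ the equivariant projection onto the subalgebra of invariants.

\subsection{Time-changes}
Put
\[I_s\psi(x)=\int_0^s\psi(u^\sigma x)\,d\sigma,\qquad \|\psi\|_{(\ell)}=\int\sup_{|s|\le\ell}|I_s\psi|\,dm.\]
With $z(x,s)=I_s\tau(x)$ we have $\tu^{z(x,s)}x=u^sx$. We abbreviate $x_t=\tu^tx$.

If $m(\psi)=0$, then (F1) gives a power saving for $\|I_s\psi\|_2$. Applying it on a grid of $\ell^c$ values of $s$, with $c$ small, we obtain $\kappa\in(0,1/10)$ such that
\begin{equation}\label{dev}
\|\psi\|_{(\ell)}\ll\ell^{1-3\kappa}\|\psi\|_{C^{1/2}}.
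\end{equation}
Call $x$ \emph{$\ell$-regular} if $|z(x,s)-s|\le\max(\ell,|s|)^{1-\kappa}$ for all $s$. By \eqref{dev}, the other points have measure $\ll\ell^{-2\kappa}$.

\subsection{Cohomology}
\begin{lem}\label{graph}
Let $\Psi_t$ be an ergodic flow with a factor $W$, and let $b$ be a real measurable function. If $b\circ\Psi_t-b$ is $W$-measurable for every $t$, then so is $b$.
\end{lem}
\begin{proof}
The difference between $b$ and its least conditional median over $W$ is invariant, hence constant.
\end{proof}

\begin{lem}\label{norm}
If $s_i\to\infty$, $s_i'/s_i\to e^\epsilon$ and $u^{s_i'}gu^{-s_i}$ is bounded, then $\Ad(g)U=e^\epsilon U$.
\end{lem}
\begin{proof}
Let $U'=\Ad(g)U$. The vectors $\Ad(u^{s_i'})U'$ are bounded, so $[U,U']=0$. Then the unipotent elements $\exp(s_i'U-s_iU')$ are bounded, and so are their logarithms.
\end{proof}

A \emph{central automorphism over} $c\in C_G(U)$ is an automorphism $Sx=u^{b(x)}cx$ of $(X,\mu)$ that commutes with $\tu^t$. On $X\times G$ consider the flow that moves both $x$ and $gx$ by $\tu^t$:
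\[(x,g)\mapsto(x_t,u^{s'}gu^{-s}),\qquad z(x,s)=z(gx,s')=t.\]

\begin{cor}\label{central}
Let $\omega$ be an ergodic probability measure for this flow under which $x$ and $gx$ have law $\mu$. Then there is a central automorphism $S$ over some $c$ such that $g\in u^{\R}c$ and $gx=Sx$ almost surely.
\end{cor}
\begin{proof}
By Poincar\'e recurrence and Lemma \ref{norm}, $g\in C_G(U)$. The coset $u^\R g$ is invariant, so it is a constant $u^\R c$. Write $gx=\tu^bcx$. The increments of $b$ depend only on $x$, so $b$ is a function of $x$ by Lemma \ref{graph}. Exchanging $x$ and $gx$ shows that $S$ is invertible.
\end{proof}

\section{Shearing property I, H\"older time-changes}\label{s3}
The hypothesis $\alpha>1/2$ enters through the next lemma and proposition. Let $\tau^{(\Lambda)}$ be a mollification of $\tau-1$ at scale $1/\Lambda$.

\begin{lem}\label{half}
With $\delta_0=\kappa(\alpha-1/2)/2$, we have $\|\tau\circ a^\epsilon-\tau\|_{(\ell)}\ll\ell^{-\delta_0}$ for $0\le\epsilon\le1/\ell$.
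\end{lem}
\begin{proof}
Let $\Lambda_0=\ell^\kappa$ and $\tau_\Lambda=\tau^{(2\Lambda)}-\tau^{(\Lambda)}$ for $\Lambda=2^j\Lambda_0$, $j\ge0$. The function $\tau^{(\Lambda_0)}\circ a^\epsilon-\tau^{(\Lambda_0)}$ has mean zero and $C^1$ norm $\ll\Lambda_0^2/\ell$. By \eqref{dev} it contributes $\ll\ell^{-\kappa}$.

Let $\psi=\tau_\Lambda\circ a^\epsilon-\tau_\Lambda$. Then $\psi=A\psi_1$, where $\psi_1=\int_0^\epsilon\tau_\Lambda\circ a^s\,ds$. In the supremum norm,
\[\|\psi\|\ll\min(1,\epsilon\Lambda)\Lambda^{-\alpha},\quad\|\oU\psi\|\ll\Lambda^{1-\alpha},\quad\|\psi_1\|\ll\epsilon\Lambda^{-\alpha},\quad\|\oU\psi_1\|\ll\epsilon\Lambda^{1-\alpha}.\]
Since $\Ad(u^\sigma)\oU=\oU+2\sigma A-\sigma^2U$, integration by parts on $X$ gives
\[\langle\psi\circ u^\sigma,\psi\rangle=-\frac{\langle\psi_1\circ u^\sigma,\oU\psi\rangle+\langle(\oU\psi_1)\circ u^\sigma,\psi\rangle}{2\sigma}+\frac\sigma2\frac d{d\sigma}\langle\psi_1\circ u^\sigma,\psi\rangle.\]
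Insert this, for $\sigma\ge1$, in $\|I_s\psi\|_2^2=2\int_0^s(s-\sigma)\langle\psi\circ u^\sigma,\psi\rangle\,d\sigma$, and integrate the last term by parts in $\sigma$. For $1\le s\le2\ell$ we get
\[\|I_s\psi\|_2^2\ll s\|\psi\|^2+s\epsilon\Lambda^{1-2\alpha}\log\ell+s^2\|\psi_1\|\|\psi\|\ll\frac s\ell\,\Lambda^{1-2\alpha}\log\ell.\]
This bound is linear in $s$. Splitting $[0,s]$ into dyadic intervals (the Rademacher--Menshov argument) therefore gives $\|\psi\|_{(\ell)}\ll\Lambda^{1/2-\alpha}\log^2\ell$. Now sum over $\Lambda$.
\end{proof}

For $p=\ou^ra^\epsilon$, define $\Theta_{x,p}$ by $z(px,s)\mapsto z(x,s')$, with $s'$ as in \eqref{mob}. Then
\begin{equation}\label{transport}
\tu^tpx=p_s\,\tu^{\Theta_{x,p}(t)}x,\qquad\dist(p_s,e)+|\Theta_{x,p}'(t)-1|^2\ll|\epsilon|+|r|(1+|t|),
\end{equation}
as long as the right side is small. Put
\[\mathcal E_{x,p}(t)=\Theta_{x,p}(t)-t+\epsilon t+rt^2,\qquad P_\delta(\ell)=\{\ou^ra^\epsilon:|\epsilon|\le\ell^{\delta-1},\ |r|\le\ell^{\delta-2}\}.\]

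\begin{prop}[Effective shearing]\label{shear}
Let $\delta=\delta_0/10$ and let $\ell$ be large.
\begin{enumerate}
\item If $p\in P_{4\delta}(\ell)$, then $\int\sup_{|t|\le\ell}|\mathcal E_{x,p}(t)|\,dm(x)\le\ell^{-4\delta}$.
\item There is a set $X_\ell$ with $m(X\setminus X_\ell)\le\ell^{-\delta}$ such that $\sup_{|t|\le\ell}|\mathcal E_{x,p}(t)|\le3$ whenever $p\in P_\delta(\ell)$ and $x,px\in X_\ell$.
\item Let $L\ge\ell$, $p=\ou^r$ and $|r|L\le\ell^{\delta-1}$. For $x$ outside a set of measure $\ell^{-\delta}$, and $t\in[-L,L]$ outside a set of measure $\ell^{-\delta}L$,
\[|\mathcal E_{x,p}(t)-\mathcal E_{x,p}(t')|\le2+|t-t'|/\ell\qquad\text{for all }|t'|\le L.\]
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $\psi=\ell\int_0^{1/\ell}\tau^{(\ell^2)}\circ a^s\,ds$. We have $|\tau-1-\tau^{(\ell^2)}|\ll\ell^{-2\alpha}$, so Lemma \ref{half} and \eqref{dev} give
\[\|\tau-1-\psi\|_{(\ell)}\ll\ell^{-\delta_0},\qquad\|A\psi+\psi\|_{(\ell)}\ll\ell^{1-\delta_0},\qquad\|\oU\psi\|_\infty\ll\ell^{2-2\alpha}\le\ell^{1-\delta_0}.\]
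Keep $s'$ fixed and differentiate $I_s\psi(px)$ in $p$. Along $a^\epsilon$ the derivative is $I_s(A\psi+\psi)(px)$. Along $\ou^r$ it is $\int_0^s[\oU\psi+2\sigma(A\psi+\psi)](u^\sigma px)\,d\sigma$. Hence, for fixed $C$,
\[\int\sup_{|s|\le C\ell}|I_s(\tau-1)(px)-I_{s'}(\tau-1)(x)|\,dm\ll\ell^{4\delta-\delta_0}.\]
For $t=z(px,s)$, the expression inside is $|\Theta_{x,p}(t)-t-(s'-s)|$. Finally $s'-s=-\epsilon s-rs^2+O(\ell^{8\delta-1})$, and by \eqref{dev} replacing $s$ by $t$ here costs $O(\ell^{4\delta-3\kappa})$ on average.

(2) Let $X_\ell$ consist of the $x$ such that $\sup_{|t|\le2\ell}|\mathcal E_{x,q}|\le1$ for nine tenths of the $q\in P_{4\delta}(2\ell)$. Its complement is small by (1). Right translation by $p$ almost preserves $P_{4\delta}(2\ell)$. So some $q$ works for $px$ while $qp$ works for $x$. Now use $\Theta_{x,qp}=\Theta_{x,p}\circ\Theta_{px,q}$.

(3) Cut the homogeneous time $s$ into blocks of length $c\ell$, with $c$ a small constant. On the block starting at $s$, apply (1) to $u^{s'}x$ and $p_s$. The $A$-coordinate of $p_s$ differs from $2rz(px,s)$ by $O(|r|L^{1-3\kappa}+r^2L^2)$ on average. Thus the oscillation of $\mathcal E_{x,p}$ on each block has mean $\ll\ell^{-4\delta}$. Apply Markov's inequality to the sum of the oscillations, and then the maximal inequality to their sequence.
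\end{proof}

\begin{cor}\label{mix}
The flow $\tu^t$ is mixing.
\end{cor}
\begin{proof}
Let $f,f'$ be bounded and Lipschitz. Substitute $a^{q/t}x$ for $x$. By Proposition \ref{shear}(1), $\int f(x_t)f'(x)\,d\mu=\int f(x_{t-q})f'(x)\,d\mu+o(1)$ as $t\to\infty$, uniformly for bounded $q$. Average over a long interval of $q$ and use the mean ergodic theorem.
\end{proof}

\section{Shearing property II, large lags}\label{s4}
\subsection{Repetitions}
Let $\ell_0\ge1$. For a function $F$ on $X$, the bold letter $\mathbf F(x)$ denotes the function $t\mapsto F(x_t)$ in $L^2([0,\ell_0],dt/\ell_0)$. Fix a real Lipschitz function $f$ with $|f|\le1$ and $\mu(f)=0$, and put
\[k(x,x')=|\langle\mathbf f(x),\mathbf f(x')\rangle|.\]
For fixed $\ell_0$, the map $\mathbf f$ is uniformly $\alpha$-H\"older. All scales below are taken large after $\ell_0$ is chosen, so the constants $C,C'$ do not depend on $\ell_0$.

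\begin{defn}
Let $L\ge1/\theta$. A \emph{$(C,L,\theta)$-repetition at $x$} consists of an increasing $C$-bi-Lipschitz map $h(t)=t+D(t)$ of $\R$ and a compact set $J\subset[-CL,CL]$ with $|J|\ge L/C$, such that for $t,t'\in J$,
\[k(x_t,x_{h(t)})\ge1/C,\qquad|D(t)|\le CL,\qquad|D(t)-D(t')|\le C(1+\theta|t-t'|).\]
Its \emph{lag} is the function $|D|$ on $J$.
\end{defn}

\begin{prop}[Repetitions are rare]\label{rare}
Given $C$ and $\gamma\in(0,1)$, there is $c>0$ with the following property. If $\ell_0$ is large and then $L$ is large, the points with a $(C,L,L^{-\gamma})$-repetition of lag at least $L^\gamma$ have measure at most $L^{-c}$.
\end{prop}

Let $E_C(R,\theta)$ be the set of points with a $(C,R+1/\theta,\theta)$-repetition of lag in $[R,4R]$. We use two elementary operations, in which $C'$ depends only on $C$.

\smallskip\noindent\textbf{Localization.}
Suppose that a set of measure $\varpi$ consists of points with a $(C,L,\theta)$-repetition of lag in $[R_-,R_+]$, where $R_-$ and $1/\theta$ are large. Then
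\[m(E_{C'}(R,\theta))\gg\varpi/\log R_+\quad\text{for some }R\in[R_-/4,R_+].\]
Indeed, by (F4), for half of the $t\in J$ the set $J$ has density $\gg1$ in every $[t,t+\ell]$ with $\ell\le2CL$. For such $t$ we have $x_t\in E_{C'}(R,\theta)$, where $R$ is the power of $2$ with $1.4R\le|D(t)|<2.8R$. Now use the invariance of $\mu$.

\smallskip\noindent\textbf{Cauchy--Schwarz.}
Let $\|w(t)\|\le1$, and let $h_j$ be finitely many increasing $C$-bi-Lipschitz maps. Suppose that $|\langle w(t),\mathbf f(x_{h_j(t)})\rangle|\ge1/C$ on sets $J_j\subset[-CL,CL]$ with $|J_j|\ge L/C$. Then, for a proportion $1/C'$ of the pairs $(i,j)$,
\begin{equation}\label{CS}
k(x_{h_i(t)},x_{h_j(t)})\ge1/C'\quad\text{on a subset of }J_i\cap J_j\text{ of measure }L/C'.
\end{equation}
This follows by integrating $(\sum_j|\langle w,v_j\rangle|)^2\le\sum_{i,j}|\langle v_i,v_j\rangle|$, with $v_j=1_{J_j}(t)\mathbf f(x_{h_j(t)})$. In particular, \eqref{CS} holds for some $i\ne j$ as soon as there are $N=N(C)$ maps.

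\subsection{Constant lags}
\begin{lem}\label{terminal}
Let $\delta_1=\delta/64$ and $c_1=\delta\delta_1/5$. Given $C$, if $\ell_0$ is large and then $R$ is large, we have $m(E_C(R,\theta))\le R^{-c_1}$ for all $\theta\le R^{-1-\delta_1}$.
\end{lem}
\begin{proof}
Let $Q$ be a large integer depending on $C$, and put $\chi(x)=\sup k(x,x_q)$ over $\sqrt Q\le|q|\le Q^3$. By Corollary \ref{mix} and the ergodic theorem, $\mu(\chi)$ is as small as we wish once $Q$ and then $\ell_0$ are large. Call a point \emph{bad} if, for some dyadic $\ell\ge R^{\delta_1/2}$, it lies outside $X_\ell$ or its average of $\chi$ over times $|t|\le2\ell$ exceeds $\mu(\chi)+1/Q$. By \eqref{dev}, bad points have measure $\ll R^{-\delta\delta_1/2}$.

Suppose $m(E_C(R,\theta))>R^{-c_1}$. Let $E'$ be the set of $(x,s)\in X\times\R$ such that:
\begin{itemize}
\item $|s|\asymp R$, and neither $x$ nor $y=u^sx$ is bad;
\item there are an increasing $C$-bi-Lipschitz map $h$ and a set $J$ on which $k(x_t,y_{h(t)})\ge1/C$ and $h(t)=t+O(1)$;
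\item $|J\cap[0,\ell]|\gg\ell$ for all $\ell\le R^{1+\delta_1}$.
\end{itemize}
Apply the localization argument to the pairs $(x_t,x_{h(t)+q})$, $q\in[0,1]$, of the given repetitions. It shows that $E'$ has measure $\gg R^{-c_1}$.

By Fubini's theorem there are $x$ and $\sigma$ with $|\sigma|\asymp R$ such that $(\ou^rx,\sigma/(1-r\sigma))\in E'$ for a set of $r\in[0,R^{-1-\delta_1/2}]$ of measure $\gg R^{-2-3\delta_1/4}$. The numbers $r\sigma$ meet $\gg_QR^{\delta_1/4}$ of the $Q$-adic intervals of a fixed length $\asymp_QR^{-1-\delta_1}$. For large $Q$, some $Q$-adic interval must therefore have at least $3N$ occupied children. This gives $r_1,\dots,r_N$, a number $\vartheta$ and a dyadic $\ell$ with
\[\vartheta\le|r_i-r_j||\sigma|\le Q\vartheta\ \ (i\ne j),\qquad Q\le\vartheta\ell\le2Q,\qquad R^{\delta_1/2}\le\ell\le R^{1+\delta_1}.\]

Let $(x^j,y^j)$ be the corresponding pairs. By \eqref{mob},
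\[x^j=\ou^{r_j-r_1}x^1,\qquad y^j=\ou^{e^{-\epsilon_j/2}(r_j-r_1)}a^{\epsilon_j}y^1,\qquad\epsilon_j=-2\log\frac{1-r_j\sigma}{1-r_1\sigma}.\]
Both displacements lie in $P_\delta(\ell)$, and their $\oU$-coordinates differ by $o(\ell^{-2})$. Transport the $j$-th pair to the first by \eqref{transport} and Proposition \ref{shear}(2). We obtain maps $h_j$ such that
\[h_j(t)=t-\epsilon_jt+O(1),\qquad k(x^1_t,y^1_{h_j(t)})\ge1/(2C)\]
on a subset of $[0,\ell]$ of measure $\gg\ell$. These implied constants do not depend on $Q$.

Now \eqref{CS} holds along the orbit of $y^1$ for some $i\ne j$. For $t\ge2\ell/\sqrt Q$ in the resulting set, $\sqrt Q\le|h_i(t)-h_j(t)|\le Q^3$. So the average of $\chi$ along this orbit is $\gg_C1$, and $y^1$ is bad. This is a contradiction.
\end{proof}

\subsection{Reduction of the lag}
Fix $\gamma$ and a small $\theta_0$. Put
\[n=\theta_0^{-\delta/16},\qquad M=3/\gamma,\qquad K^{27(M+1)}=n^{1/2}.\]

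\begin{lem}\label{descent}
Let $\theta_0\le\theta\le\theta_0^{1/2}$, $\theta R\ge n^{-1/4}$ and $\varpi=m(E_C(R,\theta))\ge1/K$. Then $m(E_{C'}(R',\theta'))\gg\varpi/\log R$, where $R'\ge K^{1/2}/4$ and either
\[\theta'=\theta,\ \ R'\ll R/K,\qquad\text{or}\qquad\theta'=K^{27}\theta,\ \ R'\ll R/K^{27M}.\]
\end{lem}
\begin{proof}
Let $L=R+1/\theta\le2n^{1/4}R$. We temporarily allow repetitions to have a linear part. Such a repetition has \emph{type} $(\vartheta,\Delta)$ if $D(t)-\vartheta t-\Delta$ is $O(\theta L)$ on $J$, with increments $O(1+\theta|t-t'|)$. We always have $|\vartheta|\ll n\theta$ and $|\Delta|\ll R$.

If two of these satisfy \eqref{CS}, then, since $\vartheta^2\ll\theta$, their quotient $h\circ h'^{-1}$ has type
\begin{equation}\label{law}
(\vartheta-\vartheta',\ \Delta-\Delta'-(\vartheta-\vartheta')\Delta').
\end{equation}
Call two types \emph{separated} if $|\vartheta-\vartheta'|\ge K\theta$ or $|\Delta-\Delta'|\ge K\theta L$. In that case the quotient has lag at least $K^{1/2}$, outside a set of measure $O(LK^{-1/2})$.

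Let $r_j=j\theta/R$ for $j\le n$. For a set of $x$ of measure $\gg\varpi$, we have $\ou^{r_j}x\in E_C(R,\theta)$ for $\gg n/K$ indices $j$. Since $n\theta^\delta\le n^{-7}$, we may also assume the conclusion of Proposition \ref{shear}(3) for all $j$, with $\ell=1/\theta$ and a window of length $O(L)$. Fix such an $x$.

Conjugate a repetition at $\ou^{r_j}x$, of type $(0,D_j)$, by $\Theta_{x,\ou^{r_j}}(t)=t-r_jt^2+\mathcal E(t)$. As $(r_jL)^2\le\theta$, we obtain a repetition at $x$ of type
\[(-2r_jD_j,\ D_j-r_jD_j^2).\]
Here $|D_j|\asymp R$, so two such types are separated unless $|i-j|\ll K$. We thus have $\gg n/K^2$ pairwise separated types. By \eqref{CS} and localization, it is enough to find $N$ separated types of repetitions at $x$ in one box, of size either
\[\text{(a)}\ \ \theta\times R/K\qquad\text{or}\qquad\text{(b)}\ \ K^{27}\theta\times R/K^{27M}.\]

Suppose there is no such box. Round the slopes $\vartheta$ to $\theta\mathbf Z$. Each rounded slope occurs $O(K)$ times, since (a) fails. So we have types $(v\theta,\Delta(v))$ for $\gg n/K^3$ distinct integers $v=O(n)$. By \eqref{CS} and \eqref{law}, $\gg n^2/K^6$ pairs $(p,v)$ give repetitions of type
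\[\big((p-v)\theta,\ \Delta(p)-\Delta(v)-(p-v)\theta\Delta(v)\big).\]
Since (a) fails for these too, for each value of $p-v$ the second coordinates lie in $O(K)$ intervals of length $K\theta L$. Hence there are $\gg n^3/K^{13}$ triples $(s,p,v)$ for which $(p,v)$ and $(s-v,s-p)$ fall in the same interval. For these triples,
\begin{equation}\label{quad}
\Delta(p)+\Delta(s-p)-\Delta(v)-\Delta(s-v)-(p-v)\theta\big(\Delta(v)-\Delta(s-p)\big)=O(K\theta L).
\end{equation}

Fix $s$ with $\gg n^2/K^{13}$ pairs $(p,v)$. By Cauchy--Schwarz, there are $p_1,p_2$ with $|p_1-p_2|\gg n/K^{26}$ that share $\gg n/K^{26}$ values of $v$. Subtracting the two relations \eqref{quad} gives
\[(p_1-p_2)\Delta(v)+v\big(\Delta(s-p_1)-\Delta(s-p_2)\big)=\text{const}+O(KL).\]
So these $\gg n/K^{26}$ types lie within vertical distance $O(K^{27}L/n)\le R/K^{27M}$ of a line. They are covered by $O(n/K^{27}+K^{27M})=O(n/K^{27})$ boxes of size (b). One box then contains $\gg K$ of them, a contradiction.
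\end{proof}

\begin{proof}[Proof of Proposition \ref{rare}]
Take $\theta_0=L^{-\gamma}$, and suppose that the measure exceeds $K^{-c_1/4}$. Localize, and apply Lemma \ref{descent} as long as $\theta R\ge n^{-1/4}$. Each step divides $R$ by $\gg K$, so the number of steps is bounded in terms of $\gamma$ and $\delta$. The quantity $R\theta^M$ grows by at most a constant factor, so $\theta\ll\theta_0^{2/3}$ throughout.

At the end we have $\theta\le R^{-1-\delta_1}$, $R\ge K^{1/2}/4$ and $m(E_{C'}(R,\theta))\ge K^{-c_1/3}$. This contradicts Lemma \ref{terminal}.
\end{proof}

\subsection{Large lags destroy correlation}
Let $\gamma=\kappa/3$, and let $\beta>0$ be small in terms of $\kappa$ and $G$. Let $\mathcal G(R)$ be the set of products $g\,\ou^ra^\epsilon u^D$ with
\[R\le|D|\le2R,\qquad|\epsilon|,\ |r|R\le R^{-\gamma},\qquad\sup_{|s|\le R}\|u^sgu^{-s}\|\le R^\beta.\]
Fix $\eta>0$ and a Lipschitz function $f'$ with $|f'|\le1$. A pair $(x,x^*)$ is \emph{$R$-exceptional} if some $R$-regular point $y\in\mathcal G(R)x^*$ satisfies
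\[\frac1R\int_0^R|\langle\mathbf f(x_t),\mathbf f'(y_t)\rangle|\,dt\ge\eta.\]

\begin{prop}\label{lag}
There is $c>0$ such that, if $\ell_0$ is large and then $R$ is large, the $R$-exceptional pairs have measure at most $R^{-c}$. This holds both for $m\times m$ and for the diagonal copy of $m$.
\end{prop}
\begin{proof}
We may assume that the measure $\varpi$ exceeds $R^{-\beta}$. Let $r_j=jR^{-1-\gamma/2}$ for $j\le R^{\gamma/4}$, and put $x^j=\ou^{r_j}x$ and $\sigma_j(s)=s/(1+r_js)$. Consider the pairs $(x^j,x^*)$ in the product case and $(x^j,x^j)$ in the diagonal case. For a set of $(x,x^*)$ of measure $\gg\varpi$, the point $x$ is $R$-regular, and $\gg\varpi R^{\gamma/4}$ of these pairs are exceptional with $x^j$ $R$-regular.

Let $y^j$ be the corresponding points, with parameters $g_j,D_j$. By \eqref{mob}, for $|s|\ll R$,
\[u^sy^j=g_j(s)\,p_j(s)\,u^{\phi_j(s)}x^*,\qquad g_j(s)=u^sg_ju^{-s},\]
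where $\dist(p_j(s),e)+|\phi_j'-1|\ll R^{-\gamma/4}$. Up to $O(R^{1-\gamma})$, $\phi_j(s)$ equals $s+D_j$ in the product case and $\sigma_j(s+D_j)$ in the diagonal case.

The paths $\Ad g_j(s)$ are polynomials of bounded degree. Sort the indices by this polynomial to accuracy $R^{-2\beta}$, by $D_j$ to accuracy $R^{1-3\beta}$, and by the remaining ambiguity in the center of $G$. There are $R^{O(\beta)}$ classes, so one class contains $N$ indices, say $1,\dots,N$. For them, $u^{\phi_j^{-1}\phi_1(s)}y^j$ is $O(R^{-\beta})$-close to $u^sy^1$.

Pass in this way from time on the orbit of $y^1$ to time on the orbit of $y^j$, and then by $\Theta_{x,\ou^{r_j}}$ to time on the orbit of $x$. We obtain maps $h_j$ with
\[h_j'=1+O(R^{-\beta/2}),\qquad h_j=\sigma_j\phi_j^{-1}\phi_1+O(R^{1-\kappa}),\]
such that $|\langle\mathbf f'(y^1_t),\mathbf f(x_{h_j(t)})\rangle|\ge\eta/3$ on a set of measure $\gg\eta R$.

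The M\"obius map $M_j$ approximating $\phi_j\sigma_j^{-1}$ determines $r_j$. Indeed, $M_j''(0)=2r_j$ in the product case, while $M_j(0)=D_j/(1+r_jD_j)$ and $M_j'(0)=(1+r_jD_j)^{-2}$ in the diagonal case. Hence $\sup_{[0,R]}|M_i-M_j|\gg R^{1-\gamma/2}$ for $i\ne j$. By (F3), $|h_i-h_j|\ge R^{1/2}$ outside a set of measure $o(R)$.

Now \eqref{CS} gives a $(C,R,R^{-\beta/2})$-repetition at $x$ of lag at least $R^{1/2}$, with $C=C(\eta)$. Proposition \ref{rare} bounds $\varpi$.
\end{proof}

\section{Invariance}\label{s5}
\subsection{Central direction}
Let $\rho\ne\mu\times\nu$ be as in Theorem \ref{A}.

\begin{prop}[Extra central invariance]\label{drift}
Suppose that $\rho_y(C_G(U)x)=0$ for $\rho$-a.e.\ $(x,y)$. Then $\rho$ is invariant under $S\times\id$, where $S$ is a central automorphism over $\exp Z$ and $0\ne Z\in\mathfrak c^+\cap V^\perp$.
\end{prop}
\begin{proof}
Consider ergodic joinings $\omega$ of $Y$ with $N$ pairwise independent copies of $X$, each joined to $Y$ by $\rho$. As $\rho$ is not the product, Bessel's inequality bounds $N$. Choose $\omega$ with $N$ maximal.

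We may assume that the flow on $Y$ is a continuous flow on a compact metric space. Choose a set $\Omega$ of positive $\rho$-measure whose first coordinates are $\ell_1$-regular for some $\ell_1$. By Egorov's theorem we may require that ergodic averages converge uniformly on $\Omega$, for functions in $C_c(X\times Y)$ and for the indicators of the sets of $\ell$-regular points, $\ell\in\mathbf N$.

Take an $\omega$-typical point $(x^1,\dots,x^N,y)$ with $(x,y)\in\Omega$, where $x=x^1$. By hypothesis there are $g_n\to e$ with $g_n\notin C_G(U)$ and $(g_nx,y)\in\Omega$. Write $g_n=\exp(Z_n)p_nu^{o(1)}$, with $Z_n\in V^\perp$ and $p_n=\ou^{r_n}a^{\epsilon_n}$. Let $T_n$ be the least $T>0$ such that
\begin{equation}\label{exit}
\|\Ad(u^T)Z_n\|=1\qquad\text{or}\qquad|\epsilon_n|+|r_n|T=T^{-\kappa/2}.
\end{equation}
Then $T_n$ is finite and tends to infinity. For $t=z(g_nx,s)\in[0,T_n/2]$,
\begin{equation}\label{disp}
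\tu^tg_nx=\exp(\Ad(u^s)Z_n)\,(p_n)_s\,u^{D_n(t)}x_t,\qquad D_n(t)=-\epsilon_nt-r_nt^2+O(T_n^{1-\kappa}).
\end{equation}
Along a subsequence, the empirical measures of $(x^1_t,\dots,x^N_t,y_t,\tu^tg_nx,D_n(t))$ on this interval converge, with the last coordinate in $[-\infty,\infty]$.

Suppose that $|D|=\infty$ has positive mass. Since $D_n'$ is bounded, this part is invariant. After normalization it is a joining $\omega'$ that extends $\omega$ by a further copy $x'$, joined to $Y$ by $\rho$.

Fix $j,f,f',\eta$ and a large $\ell_0$. When $R\le|D_n(t)|\le2R$ and $R$ is large, \eqref{disp} shows that $\tu^tg_nx\in\mathcal G(R)x_t$. The pair $(x^j,x)$ is typical for the diagonal measure or for the product measure. By Proposition \ref{lag}, for large $R_0$ and $n$, all but a proportion $\eta$ of the times $t$ have two properties: $(x^j_t,x_t)$ is not $R$-exceptional for any dyadic $R\ge R_0$, and $\tu^tg_nx$ is $R_0$-regular. Cover those among them with $|D_n(t)|\ge R_0$ by the corresponding intervals $[t,t+R]$, with multiplicity at most $2$. This gives
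\[\int|\langle\mathbf f(x^j),\mathbf f'(x')\rangle|\,d\omega'\ll\eta.\]
Let $\ell_0\to\infty$ and then $\eta\to0$. We find that $x'$ is independent of each $x^j$ in almost every ergodic component of $\omega'$. This contradicts the choice of $N$.

So $D_n$ is tight. By \eqref{disp} and (F3), the first alternative in \eqref{exit} holds for large $n$. The polynomials $\sigma\mapsto\Ad(u^{\sigma T_n})Z_n$ subconverge to a nonzero polynomial. Its values commute with $U$ because $T_n\to\infty$, and they have no component of weight zero because $Z_n\to0$. So they lie in $\mathfrak c^+\cap V^\perp$.

Finally, record the group element in \eqref{disp} as an extra coordinate. The empirical measures remain tight. Apply Corollary \ref{central} to an ergodic component of a limit.
\end{proof}

For $\tau\equiv1$, Moore's theorem would now finish the argument. In general we know no integrability for the displacement of $S$ along the flow, so we need a substitute.

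\begin{prop}[Ergodicity of central automorphisms]\label{moore}
A central automorphism $S$ over $c=\exp Z$, with $0\ne Z\in\mathfrak c^+\cap V^\perp$, is ergodic.
\end{prop}
\begin{proof}
Suppose that $F\circ S=F$, where $F\ne0$ is real, $|F|\le1/2$ and $\mu(F)=0$. Choose $f$ as in Section \ref{s4} with $2\eta:=\|F\|_2^2-2\|F-f\|_2>0$, and fix a large $\ell_0$. Note that
\begin{equation}\label{kF}
k(x,x')\ge\|\mathbf F(x)\|^2-\|\mathbf F(x)-\mathbf F(x')\|-\|(\mathbf F-\mathbf f)(x)\|-\|(\mathbf F-\mathbf f)(x')\|.
\end{equation}
Write $S^nx=u^{b_n(x)}c^nx$, and let $\bar b_n$ be a median of $b_n$. Everything below depends on $n\to\infty$, and ``w.h.p.'' means with probability tending to $1$.

By \eqref{kF} and the ergodic theorem, w.h.p.\ the average of $k(x_t,(S^nx)_t)$ over $[0,R]$ exceeds $\eta$ for all $R\ge n$. Proposition \ref{lag} then shows that $|b_n|\le n^{O(1)}$ w.h.p. So the number
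\[\lambda=\inf\{\lambda'>0:\ |b_n-\bar b_n|\le n^{\lambda'}\text{ w.h.p.}\}\]
is finite. We show both $\lambda>0$ and $\lambda=0$. Let $L=n^{\lambda+\epsilon}$ and $\xi=\kappa/8$. The constants $B_0,B,B_1$ below do not depend on $\epsilon>0$.

\emph{Step 1: matchings.} Let $x,x'$ be random points whose laws have bounded densities. Say that they are \emph{matched with lag $h(0)$} if there is a random diffeomorphism $h$ of $\R$ with $h'=1+O(L^{-\xi/4})$ and $h(0)=O(L)$, such that for each fixed $C$,
\[\frac1L\int_{-CL}^{CL}\|\mathbf F(x'_{h(t)})-\mathbf F(x_t)\|\,dt\to0\quad\text{in probability.}\]
Matchings can be composed and inverted. By \eqref{kF} and Proposition \ref{rare}, applied on the window $[0,\max(L,|h(0)|)]$, a matching of $x$ with itself has $|h(0)|\le L^{1-\xi/8}$ w.h.p.

Let $\mathbf H$ be the group of sequences $g$ in $G$ for which $x$ and $gx$ are matched. The lag $\Lambda_g(x)$ is well defined up to $O(L^{1-\xi/8})$. To the same accuracy, $\Lambda_{gg'}(x)=\Lambda_g(g'x)+\Lambda_{g'}(x)$. We have three sources of matchings.
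\begin{itemize}
\item For a suitable $B_0$, points that are $O(L^{-B_0})$-close w.h.p.\ are matched with lag $0$, by Lusin's theorem.
\item If $|r|\ll L^{-1-\xi}$, then $\ou^r\in\mathbf H$ with lag $0$, by \eqref{transport} and Lusin's theorem.
\item If $j\le n$ and $|s-\bar b_j|\ll L$, then $u^sc^j\in\mathbf H$ with lag $b_j-s+O(L^{1-\kappa})$, because $F\circ S^j=F$.
\end{itemize}

\emph{Step 2: every $g\in\mathbf H$ has $\|g\|\ll L^B$.} Suppose that $\|g\|\ge L^B$ along a subsequence. Test (F1) on a partition of unity of mesh $L^{-B_0}$. For large $B$, this shows that $(x,gx)$ can be coupled with an independent pair so that the two pairs are $O(L^{-B_0})$-close w.h.p.

Thus independent points $x,x'$ are matched, with lag at most $CL$ in absolute value. The same holds for $u^{3CL}x$ and $x'$. Composing, we match $x$ with itself with a lag of size $\asymp L$. This is impossible by Step 1.

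Apply the bound to $u^{\bar b_n}c^n=\exp(\bar b_nU+nZ)$. Since $Z\notin\R U$, we obtain $\lambda+\epsilon\ge1/B_1$ for some $B_1\ge8$. Hence $\lambda>0$.

\emph{Step 3: invariance along $\oU$.} Let $\sigma=\xi/(dB_1)$, $q=\lfloor n^\sigma\rfloor$, $j=\lfloor n/q\rfloor$ and $n'=qj$. Write $\equiv$ for equality up to $O(L^{1-\sigma})$ w.h.p. Then $b_j\equiv\bar b_j$.

The cocycle identity gives $|\bar b_{i+i'}-\bar b_i-\bar b_{i'}|\le3L$ for $i+i'\le n$. Hence $|\bar b_{n'}/q-\bar b_j|\le3L$. So $w=u^{\bar b_{n'}/q}c^j$ belongs to $\mathbf H$, and $\Lambda_w\equiv\text{const}$. For $v=w^q$ we have $\Lambda_v\equiv b_{n'}-\bar b_{n'}$.

Put $Z_i=L^{-1-\xi}\Ad(w^i)\oU$ for $0\le i<d$. For bounded $s$, the element $\exp(sZ_i)$ lies in $\mathbf H$ and has lag $\equiv0$. Let $|r|\le L^{-1-3\xi}$. Since $\Ad(w^i)$ is a polynomial in $i$ of degree less than $d$, interpolation gives
\[\Ad(v)(r\oU)=\sum_is_iZ_i,\qquad|s_i|\ll q^dL^{-2\xi}\le L^{-\xi}.\]

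The free nilpotent Lie group of step $Q$ is generated by the one-parameter subgroups of its generators. So there is a word $w_*$ of bounded length in elements $\exp(\text{const}\cdot s_iZ_i)$ with the following property: $\Ad(v\ou^rv^{-1}w_*^{-1})-1$ is a fixed noncommutative polynomial in the $s_i\ad Z_i$, with no terms of degree at most $Q$. Each monomial in the $\ad Z_i=\log\Ad\exp Z_i$ is a fixed linear combination of elements of $\Ad\mathbf H$. By Step 2, the polynomial is $O(L^{B-Q\xi})$.

Take $Q$ large. Then $v\ou^rv^{-1}w_*^{-1}$ is $L^{-B_0}$-close to the center, and hence to $e$ by continuity in $r$. Thus $v\ou^rv^{-1}$ has lag $\equiv0$. From $v\ou^r=(v\ou^rv^{-1})v$ we conclude that $b_{n'}\circ\ou^r\equiv b_{n'}$.

\emph{Step 4: the spectral gap.} Both $x$ and $S^{n'}x$ are $L$-regular w.h.p. Since $S$ commutes with $\tu^t$, we get $b_{n'}\circ u^s\equiv b_{n'}$ for $|s|\le L^{1+4\xi}$.

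The sequences $g$ with $b_{n'}\circ g\equiv b_{n'}$ form a group. By \eqref{mob} it contains $a^{2\log(1+L^\xi)}$. Conjugating by powers of this element, we see that it contains every bounded sequence in $G_0$.

So the truncation of $(b_{n'}-\bar b_{n'})/L^{1-\sigma/2}$ to $[-1,1]$ is almost $G_0$-invariant. It has median $0$, so it tends to $0$ in measure by (F1). Also $b_n=b_{n'}+b_{n-n'}\circ S^{n'}$ with $n-n'<q$. Hence $\lambda\le(\lambda+\epsilon)(1-\sigma/2)$ for every $\epsilon>0$, and $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The function $\rho_y(C_G(U)x)$ is invariant, hence constant. If it vanished, $\rho$ would be invariant under $S\times\id$ with $S$ ergodic, and so would be the product. Thus it equals $1/n$ for some integer $n$.

Choosing one of the $n$ orbits defines an $n$-point extension $\widehat Y$ of $Y$. For almost every $x$, the stabilizer of $x$ in $C_G(U)$ is central in $G$. Indeed, by irreducibility, an element of $\Gamma$ centralizing a nonzero ideal of $\mathfrak g$ is central.

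In the relatively independent self-joining of $\rho$ over $\widehat Y$, we therefore have $x'=gx$ for a finite nonempty set of $g\in C_G(U)$. By Corollary \ref{central}, almost every ergodic component is the graph of an automorphism. Veech's theorem \cite{V,JR} says that an extension with this property is a compact group extension.
\end{proof}

\subsection{Opposite unipotent direction}
Fix a compact set $K_0\subset X$ of positive measure and a small $\epsilon_0>0$. Put $g^{[\ell]}=a^{-\log\ell}ga^{\log\ell}$ and
\[\mathcal B(\ell)=\{g:\ \dist(g,e)\le\epsilon_0,\ \|\Ad g^{[\ell]}-\pi\Ad g\|\le\ell^{-\kappa/2}\}.\]
Call $g$ \emph{$\vartheta$-flat} if $\|\Ad g-\pi\Ad g\|\ll\vartheta$ and $\dist(g,e)\le C\epsilon_0$, where $C$ depends only on $G$ and the triple. Flatness survives boundedly many products, inversions, and conjugations by bounded elements of $G_0$.

Let $g\in\mathcal B(\ell)$ with $\ell$ large. The norm of each weight component of $\Ad g^{[l]}$ is monotone in $l$. So $g^{[l]}$ stays near $e$ for $1\le l\le\ell$, and $g^{[\ell]}$ is $\ell^{-\kappa/2}$-flat.

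Say that $x$ is \emph{recurrent at scale $\ell$} if $a^{-s}x$ is within distance $1$ of $K_0$ for some $s\in[(1-\frac\kappa{20d})\log\ell,\log\ell]$. By the ergodic theorem, almost every $x$ visits $K_0$ itself in all such intervals with $\ell$ large. If $x$ is recurrent at a large scale $\ell$, then
\begin{equation}\label{stab}
gx=x\ \text{ and }\ g^{[\ell]}\text{ is }\ell^{-\kappa/10}\text{-flat}\quad\Longrightarrow\quad g=e.
\end{equation}
Indeed, $a^{-s}ga^s$ fixes $a^{-s}x$ and is $O(\epsilon_0)$-close to $e$. This determines the choice of $\epsilon_0$.

\begin{lem}[Basic lemma]\label{basic}
Given $M$, let $\ell_2$ be large and $T\ge\ell_2$. Let $x,x'\in X$, $J\subset[0,T]$ and $\phi:J\to\R$. Suppose that for $s,s'\in J$:
\begin{itemize}
\item $|\phi(s')-\phi(s)-(s'-s)|\le M(1+|s'-s|^{1-\kappa})$;
\item $u^sx$ is recurrent at all scales in $[\ell_2,T]$;
\item $u^{\phi(s)}x'=g_su^sx$, where $g_s\in\mathcal B(\ell)$ for all $\ell\in[\ell_2,2\ell_2]$.
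\end{itemize}
Then there is $g$ such that $g_s=u^{\phi(s)}gu^{-s}\in\mathcal B(T)$ for all $s\in J$ outside a set of measure $\ll\ell_2^{-\kappa/(8d)}T$.
\end{lem}
\begin{proof}
Suppose that $g_s,g_{s'}\in\mathcal B(\ell)$ and $|s-s'|\le2\ell$. The element $g_s^{-1}u^{\phi(s)-\phi(s')}g_{s'}u^{s'-s}$ fixes $u^sx$ and satisfies the hypothesis of \eqref{stab}. Hence
\begin{equation}\label{lift}
g_{s'}=u^{\phi(s')-\phi(s)}g_su^{s-s'}.
\end{equation}

We induct over the scales $\ell=2^{-i}T\ge\ell_2$. Suppose that $g_s\in\mathcal B(\ell)$ on what remains of $J$. Cut $[0,T]$ into intervals of length $2\ell$, and discard those in which $J$ has density below $\ell^{-\kappa/(8d)}$. Let $s$ lie in a retained interval, and put $W=\Ad g_s^{[2\ell]}$.

The $\End_+$-part of every $\Ad g_{s'}^{[2\ell]}$ is $O(\ell^{-1/2})$. By \eqref{lift}, the $\End_+$-part of $\Ad(u^\sigma)W\Ad(u^{-\sigma})$ is $O(\ell^{-\kappa}\|W\|)$ on a set of $\sigma\in[-1,1]$ of measure at least $\ell^{-\kappa/(8d)}$. This part is a polynomial in $\sigma$ of degree at most $2d$. Its highest weight coordinates show that it vanishes identically only when $W=\pi W$. By (F3),
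\[\|W-\pi W\|\ll\ell^{-3\kappa/4}\|W\|.\]
As $\pi W=\pi\Ad g_s$ is bounded, $g_s\in\mathcal B(2\ell)$. The discarded measures form a geometric series. At the last scale, \eqref{lift} gives $g$.
\end{proof}

Theorem \ref{A} supplies the third hypothesis of this lemma.

\begin{lem}\label{coin}
Let $\rho\ne\mu\times\nu$ be as in Theorem \ref{A}, with $Y$ a Polish metric space. There are compact sets $\Omega$ of measure arbitrarily close to $1$, each with a number $N_0$, that have the following property. For each $\ell_2$ there is $\epsilon_1>0$ such that, among any $N_0$ points $(x^j,y^j)\in\Omega$ whose $Y$-coordinates are $\epsilon_1$-close, two satisfy $x^j=gx^i$. Here every element $\epsilon_1$-close to $g$ lies in $\mathcal B(\ell)$ for all $\ell\in[\ell_2,2\ell_2]$.
\end{lem}
\begin{proof}
There are finitely many measurable maps $\psi_i:Y\to X$ such that, on a set of large measure, $x=c\psi_i(y)$ for some $i$ and some $c\in C_G(U)$ with $\dist(c,e)\le\epsilon_0/4$. Make the $\psi_i$ continuous by Lusin's theorem, and take two points with the same $i$. Their displacement is close to some $c\in C_G(U)$ with $\dist(c,e)\le\epsilon_0/2$. Finally, $\Ad c-\pi\Ad c\in\End_+$, so $\|\Ad c^{[\ell]}-\pi\Ad c\|\ll\epsilon_0\ell^{-1/2}$.
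\end{proof}

For the rest of this section, the flow on $Y$ is also an $\alpha$-time-change, and $\rho\ne\mu\times\nu$. We write $u,a,\ou$ in both groups. On $W=X\times Y$, use the flow
\[\Phi_s(x,y)=(u^{\phi(w,s)}x,u^sy),\qquad w=(x,y),\qquad z_X(x,\phi(w,s))=z_Y(y,s).\]
It preserves the ergodic probability measure $\rho'=\tau_Y^{-1}\rho$, whose $Y$-marginal is $m_Y$.

Take $\Omega$ from Lemma \ref{coin} with $\rho'(\Omega)>0.99$. We may assume that the regularity of $x$ and $y$, and the visits of $a^{-s}x$ to $K_0$, are uniform on $\Omega$. Call $w$ \emph{$T$-good} if $x$ and $y$ are $T$-regular and $\Phi_sw\in\Omega$ for nine tenths of the $s\in[0,T/2]$.

For points $w^j=(x^j,\ou^{r_j/T}y)$, put
\[M_j(s)=\frac s{1-r_js/T},\qquad w^j(s)=\Phi_{M_j(s)}w^j,\qquad\phi_j(s)=M_j^{-1}\big(\phi(w^j,M_j(s))\big).\]

\begin{prop}\label{opp}
There is $r_0>0$ with the following property. Let $T$ be large, and let $w^1,\dots,w^{2N_0}$ as above be $T$-good, with $|r_j|\le r_0$. Then there are $i\ne j$ and $g$ such that
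\begin{equation}\label{oppeq}
x^j=\ou^{r_j/T}g\,\ou^{-r_i/T}x^i,\qquad g^{[T]}\text{ is }T^{-\kappa/2}\text{-flat}.
\end{equation}
Moreover, for a set of $s\in[0,T/2]$ of measure $\gg T$, the element $g_s=u^{\phi_j(s)}gu^{-\phi_i(s)}$ lies in $\mathcal B(T)$, and $\pi\Ad g_s=\pi\Ad g+o(1)$.
\end{prop}
\begin{proof}
Let $\check x^j=\ou^{-r_j/T}x^j$. By \eqref{mob}, the coordinates of $(u^{\phi_j(s)}\check x^j,u^sy)$ and $w^j(s)$ differ by elements $\ou^{O(r_0/T)}a^{O(r_0)}$. So $u^{\phi_j(s)}\check x^j$ is recurrent at all large scales up to $T$ whenever $w^j(s)\in\Omega$. Regularity gives $\phi_j(s)=s+O(T^{1-\kappa})$. It also gives the first hypothesis of Lemma \ref{basic} for $\phi_j$ at these times, with $M$ depending only on $\Omega$.

For at least half of the times $s$, at least $N_0$ of the points $w^j(s)$ lie in $\Omega$. Choose $\ell_2$ large in terms of $N_0$ and $M$, and then $r_0$ small. By Lemma \ref{coin}, one pair $\check x^i,\check x^j$ satisfies the hypotheses of Lemma \ref{basic}, with $\phi=\phi_j\phi_i^{-1}$, on a set of measure $\gg T/N_0^2$. That lemma gives $g$. The assertions about $g$ follow from $g_s\in\mathcal B(T)$ and $\phi_j-\phi_i=O(T^{1-\kappa})$.
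\end{proof}

\subsection{Normal direction}
\begin{prop}[Extra normal invariance]\label{normal}
For a suitable $\mathfrak{sl}_2$-triple through $U_X$, there are $\epsilon>0$ and an automorphism
\[\mathcal A(x,y)=(u^{b(x,y)}a^\epsilon x,\ a^\epsilon y)\]
of $(W,\rho')$ such that $\mathcal A\Phi_s=\Phi_{e^\epsilon s}\mathcal A$.
\end{prop}
\begin{proof}
Fix distinct $r_j\in[0,r_0]$, $j\le2N_0$, and let $T\to\infty$. Since $m_Y$ is $\ou$-invariant, we can choose the $w^j$ to be $T$-good and to lie in a fixed set of uniformly generic points. Along a subsequence, the pair $(i,j)$ of Proposition \ref{opp} is fixed and $\pi\Ad g\to\zeta$, where $\zeta$ is invertible.

Consider the empirical measures of $(s/T,w^i(s),w^j(s),g^*(s))$. Here $g^*(s)$ is the displacement between the $X$-coordinates, continued from \eqref{oppeq}. It is bounded for a positive proportion of times, so there is a nonzero vague limit on the space of $(\sigma,w,w',g^*)$. Put
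\[\epsilon(\sigma)=2\log\frac{1-r_i\sigma}{1-r_j\sigma}.\]
The limit has the following properties.
\begin{itemize}
\item Its $(\sigma,w)$- and $(\sigma,w')$-marginals are absolutely continuous with respect to $d\sigma\times\rho'$.
\item By \eqref{mob}, $y'=a^{\epsilon(\sigma)}y$.
\item It is invariant under the flow that acts by $\Phi_s$ on $w$ and by $\Phi_{e^{\epsilon(\sigma)}s}$ on $w'$, and carries $g^*$ along.
\item Since $g_s\in\mathcal B(T)$, we have $\Ad g^*\in\zeta\Ad a^{\epsilon(\sigma)}+\End_+$ on a set of positive measure.
\end{itemize}

Take an ergodic component that charges this last set. Argue as in Corollary \ref{central}, using Lemmas \ref{norm} and \ref{graph}. The component is the graph of an automorphism $(x,y)\mapsto(u^{b(x,y)}g_\sigma x,a^{\epsilon(\sigma)}y)$ that rescales $\Phi$ by $e^{\epsilon(\sigma)}$. Here $\Ad(g_\sigma)U=e^{\epsilon(\sigma)}U$ and $\Ad g_\sigma\in\zeta\Ad a^{\epsilon(\sigma)}+\End_+$.

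Such components exist for two different values of $\sigma$, and $\zeta$ cancels in the quotient of the two automorphisms. After taking a power to remove a central element, the group element becomes $\exp(Z)a^\epsilon$ with $Z\in\mathfrak c^+$ and $\epsilon>0$. As $\Ad a^\epsilon$ expands the nilpotent algebra $\mathfrak c^+$, this element is conjugate to $a^\epsilon$ under $\exp\mathfrak c^+$. Conjugate the triple accordingly.
\end{proof}

From now on we use this triple. The results of the preceding subsection hold for it as well. Define $B_k$ by
\[\mathcal A^kw=(a^{k\epsilon}u^{B_k(w)}x,\ a^{k\epsilon}y).\]

\begin{prop}\label{tight}
The sequence $(B_k)_{k\ge1}$ is tight.
\end{prop}
\begin{proof}
Let $\Omega_T$ be the set of $w$ that are $T'$-good, with $x$ recurrent at scale $T'$, for all $T'\ge T$. Then $\rho'(\Omega_T)\to1$. Put $\vartheta=T^{-\kappa/10}$ and
\[E=\{w\in\Omega_T\cap\mathcal A^{-k}\Omega_T:\ T\le|B_k(w)|\le2T\}.\]
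Summing over dyadic $T$, it suffices to prove $\rho'(E)\ll\vartheta$ uniformly in $k$.

Suppose that $w^j=(x^j,\ou^{r_j/T}y)\in E$ for $j\le N$. Suppose also that the $r_j\in[0,\vartheta]$ are $\vartheta^3$-separated, and that the numbers $b_j=B_k(w^j)/T$ lie in an interval of length $\vartheta$. Proposition \ref{opp} applies to the $w^j$ at scale $T$, and to the $\mathcal A^kw^j$ at scale $e^{k\epsilon}T$. If $N$ is a large constant, Ramsey's theorem gives one pair $i\ne j$ that satisfies \eqref{oppeq} at both scales. With $\hat x=a^{-\log T}x$, this says
\[\hat x^j=\ou^{r_j}g\,\ou^{-r_i}\hat x^i,\qquad u^{b_j}\hat x^j=\ou^{r_j}g'\ou^{-r_i}u^{b_i}\hat x^i,\]
where $g$ and $g'$ are $T^{-\kappa/2}$-flat.

Let $r=r_j-r_i$ and $h=u^{-b_i}\ou^{-r}u^{b_j}\ou^r$. The two relations show that $hg''$ fixes $\hat x^i$, for some $T^{-\kappa/2}$-flat $g''$. Since $\dist(h,e)\ll\vartheta$, \eqref{stab} gives $hg''=e$. Thus $h\in G_0$ is $T^{-\kappa/2}$-flat, and so $\dist(h,e)\ll T^{-\kappa/2}$. But as a $2\times2$ matrix, $h$ has the diagonal entry $1-rb_j$, and $|rb_j|\ge\vartheta^3$. This is impossible for large $T$.

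So, for each $y$, the $r\in[0,\vartheta]$ for which $\ou^{r/T}y$ lies in the projection of $E$ are covered by $O(1/\vartheta)$ intervals of length $\vartheta^3$. Hence this projection has $m_Y$-measure $\ll\vartheta$.
\end{proof}

\section{Applications}\label{s6}
\subsection{Joinings of two time-changes}
We keep the notation above. The relation $\mathcal A^k\Phi_s=\Phi_{e^{k\epsilon}s}\mathcal A^k$ reads
\[B_k(\Phi_sw)+\phi(w,s)=B_k(w)+e^{-k\epsilon}\phi(\mathcal A^kw,e^{k\epsilon}s).\]
The last term tends to $s$ in measure. By Proposition \ref{tight}, the laws of $(w,B_k(w))$ have a limit point that is a probability measure. It is invariant under $(w,B)\mapsto(\Phi_sw,B+s-\phi(w,s))$. By Lemma \ref{graph}, an ergodic component is the graph of a function $B$. Thus
\[\Xi(w)=(u^{B(w)}x,y)\quad\text{satisfies}\quad\Xi\Phi_s=(u^s\times u^s)\Xi.\]

The measure $\Xi_*\rho'$ is ergodic, and its $Y$-marginal is $m_Y$. Its $X$-marginal is invariant and carried by $m_X$-generic points, so it is $m_X$. It is not the product, because its fibers lie in finitely many $C_G(U)$-orbits.

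By (F2), $\Xi_*\rho'$ is the Haar measure on a closed orbit $Z$ of a connected subgroup $H\subset G_X\times G_Y$. Both projections of $H$ are onto. Hence $\mathfrak h\cap\mathfrak g_X$ and $\mathfrak h\cap\mathfrak g_Y$ are ideals. If either were nonzero, it would act ergodically by (F1), and the measure would be the product. So both projections are local isomorphisms with finite kernel, and $Z$ is a common finite cover.

Write $x=\tu_X^{\beta(w)}\pi_X\Xi(w)$. Then
\[\beta(\Phi_sw)-\beta(w)=z_Y(y,s)-z_X(\pi_X\Xi(w),s).\]
By Lemma \ref{graph}, $\beta$ is a function on $Z$, and this identity is \eqref{coh}. So $\rho=\tau_Y\rho'$ is algebraic.

\subsection{Joinings of several time-changes}
\begin{lem}\label{pid}
An ergodic joining of $\alpha$-time-changes with pairwise independent coordinates is the product.
\end{lem}
\begin{proof}
Otherwise pass to a minimal dependent subfamily. Write its space as $X\times Y$, where $Y=Y_1\times Y'$ and $X$, $Y_1$ are single coordinates. Any two of $X,Y_1,Y'$ are then independent.

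Apply Lemma \ref{coin}, with regularity and recurrence uniform on $\Omega$. For $2N_0$ distinct small numbers $p_j$, choose generic points $(x^j,\tu^{p_j}y_1,y')$. Their $Y$-coordinates stay close for all time. As in Proposition \ref{opp}, Lemmas \ref{coin} and \ref{basic} give, for each large $T$, a pair $i\ne j$ and a displacement from $x^i$ to $x^j$ that is bounded for a positive proportion of $[0,T]$.

Take an ergodic component of a vague limit of the empirical measures, and apply Corollary \ref{central}. We find that the joining is invariant under $S\times\tu^p\times\id$, with $p\ne0$ and $S$ an automorphism of $X$.

For a bounded function $\varphi$ on $Y'$, the conditional expectation of $\varphi$ on $X\times Y_1$ is therefore $S\times\tu^p$-invariant. By Corollary \ref{mix} it depends only on $X$. It is constant, because $X$ and $Y'$ are independent. So the joining is the product, a contradiction.
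\end{proof}

\begin{proof}[Proof of Theorem \ref{B} and Corollary \ref{C}]
Given an ergodic joining, write $i\sim j$ if the coordinates $i$ and $j$ are dependent. By the case of two flows, each then determines the other up to finitely many choices. So $\sim$ is an equivalence relation.

The marginal on a class $I$ is algebraic, by induction. Indeed, an algebraic joining of some of its coordinates is a factor of an $\alpha$-time-change on a cover $Z$. Lift to an ergodic joining of $Z$ with the next coordinate, and apply the case of two flows.

Now lift the whole joining to an ergodic joining of the covers $Z_I$. These are pairwise independent, since otherwise two classes would merge. Lemma \ref{pid} shows that they are independent.

Conversely, the map defining an algebraic joining is equivariant by \eqref{coh}. Its $i$-th coordinate is almost surely $\mu_i$-generic, so it has law $\mu_i$. Products of algebraic joinings are ergodic by Corollary \ref{mix}. This proves Theorem \ref{B}. Corollary \ref{C} follows, using Lemma \ref{graph} for its last assertion.
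\end{proof}

\subsection{Time-changes of exponent below one half}\label{sharp}
\begin{proof}[Proof of Theorem \ref{D}]
We find a H\"older function cohomologous to the number of crossings of a transversal. Use coordinates $(t,s,r)\mapsto u^ta^s\ou^rx_0$ on a small cube $[-3\epsilon,3\epsilon]^3$. A \emph{crossing} of an orbit arc is a point $(s,r)$ where it meets $\{t=0\}$.

The crossings of an arc of length $T\ge1$ have $c/T$-separated $r$-coordinates. Indeed, two crossings give a nontrivial stabilizer element $\ou^{r-r'}a^{-s'}u^ta^s$ with $|t|\le T$. If $|r-r'|<c/T$, a conjugate of it by the diagonal flow is smaller than the injectivity radius.

\emph{Step 1: the transversal.} Let $M$ be a large integer. Below, $C$ denotes constants independent of $M$. With $\Lambda(r)=\max(0,1-|r|)$ and coefficients $\xi_{k,i}\in[0,1]$, put
\[\omega_n(r)=\sum_{k=2}^nM^{1-k}\sum_{i\in\mathbf Z}\xi_{k,i}\Lambda(M^kr-i),\qquad\omega=\lim\omega_n.\]
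Then $\omega_n$ is $nM$-Lipschitz and $|\omega-\omega_n|\le2M^{-n}$. Let $\mathcal N_n$ be the set of $(s,r)$ with $r$ within $10M^{-n}$ of $[0,\epsilon]$ and $s$ within $10M^{-n}$ of $\omega_n(r)$ or $\omega_n(r)+\epsilon$. Let $\nu_n$ be the largest number of crossings in $\mathcal N_n$ by an arc of length $M^n$.

Given $\omega_n$, choose the $\xi_{n+1,i}$ independently and uniformly. An arc of length $M^{n+1}$ has at most $M\nu_n$ crossings in $\mathcal N_n$. Each lies in $\mathcal N_{n+1}$ with probability at most $C/M$, even if $10$ is replaced by $11$ in its definition. By the separation above, these events split into $C$ independent families.

All such arcs are $M^{-3n}$-close to one of $M^{Cn}$ arcs. Chernoff's bound and a union bound therefore give a choice with $\nu_{n+1}\le C(\nu_n+n\log M)$. So we can arrange that $\nu_n\ll_MC^n$.

Let $\mathcal D=\{0<r<\epsilon,\ \omega(r)<s<\omega(r)+\epsilon\}$. The $2M^{-n}$-neighborhood of its two curved sides lies in $\mathcal N_{n'}$, where $M^{n-n'}\ll_Mn$. The two straight sides are handled by the separation of crossings. Hence every arc of length $M^n$ has $\ll_MC^n$ crossings within $2M^{-n}$ of $\partial\mathcal D$. Fix this value of $C$.

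\emph{Step 2: the time-change.} Let $\varphi\ge0$ be smooth, supported in $(0,\epsilon)$, with integral $1$. Put
\[\chi_n=\min\big(1,(M^n\dist(\cdot,\mathcal D^c)-1)_+\big).\]
For a large $n_0$, let $\psi_{n_0}=\varphi(t)\chi_{n_0+1}$, and let $\psi_n=\varphi(t)(\chi_{n+1}-\chi_n)$ for $n>n_0$. These nonnegative functions sum to $\psi=\varphi(t)1_{\mathcal D}$. Define
\[T_n=(M/2C)^n,\qquad\tau_n=T_n^{-1}I_{T_n}\psi_n,\qquad\tau=\sum_{n\ge n_0}\tau_n.\]
By minimality of the horocycle flow, $\tau_{n_0}>0$ if $n_0$ is large.

The derivatives of $\psi_n$ are $O(1)$ along $U$ and $O_M(M^n)$ along $A$ and $\oU$. Step 1 and the formula for $\Ad(u^t)$ give
\[\|\tau_n\|_\infty\ll_M(2C^2)^nM^{-n},\qquad\operatorname{Lip}(\tau_n)\ll_MC^nM^n.\]
Thus $\|\tau_n\|_{C^\alpha}\ll_M(2C^2M^{2\alpha-1})^n$. For large $M$ this is summable, so $\tau\in C^\alpha$.

The difference $\tau_n-\psi_n$ has a transfer function of $L^1$ norm at most $T_nm(\psi_n)\ll_M2^{-n}$. So $\tau$ is cohomologous to $\psi$. Let $F_0=\exp(2\pi i\,1_{\mathcal D}\int_0^t\varphi)$ in the cube, and $F_0=1$ elsewhere. Then $F_0\circ u^s=e^{2\pi iI_s\psi}F_0$. Correcting $F_0$ by the transfer function gives $F$ with $|F|=1$ and $F\circ u^s=e^{2\pi iI_s\tau}F$.

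So the time-change by $\tau/m(\tau)$ has a positive eigenvalue. Replacing $\tau$ by $\tau\circ a^s$ rescales this eigenvalue to any prescribed positive number.
\end{proof}

\begin{thebibliography}{DKW}
\bibitem[AFR]{AFR} M. Artigiani, L. Flaminio and D. Ravotti, \emph{On rigidity properties of time-changes of unipotent flows}, arXiv:2209.01253.
\bibitem[DKW]{DKW} C. Dong, A. Kanigowski and D. Wei, \emph{Rigidity of joinings for some measure-preserving systems}, Ergodic Theory Dynam. Systems 42 (2022).
\bibitem[GT]{GT} B. Green and T. Tao, \emph{An inverse theorem for the Gowers $U^3(G)$ norm}, Proc. Edinb. Math. Soc. 51 (2008).
\bibitem[JR]{JR} A. del Junco and D. Rudolph, \emph{On ergodic actions whose self-joinings are graphs}, Ergodic Theory Dynam. Systems 7 (1987).
\bibitem[KM]{KM} D. Kleinbock and G. Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. 138 (1999).
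\bibitem[KS]{KS} D. Kelmer and P. Sarnak, \emph{Strong spectral gaps for compact quotients of products of $PSL(2,\R)$}, J. Eur. Math. Soc. 11 (2009).
\bibitem[LW]{LW} E. Lindenstrauss and D. Wei, \emph{Time change rigidity for unipotent flows}, arXiv:2502.08081.
\bibitem[Mar]{M} B. Marcus, \emph{Ergodic properties of horocycle flows for surfaces of negative curvature}, Ann. of Math. 105 (1977).
\bibitem[NW]{NW} H.-H. Nguyen and D. Wei, \emph{Rigidity of time changes of $\mathfrak{sl}_2$-induced unipotent flows on finite volume quotients}, arXiv:2611.15182.
\bibitem[R83]{R83} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983).
\bibitem[R86]{R86} M. Ratner, \emph{Rigidity of time changes for horocycle flows}, Acta Math. 156 (1986).
\bibitem[R87]{R87} M. Ratner, \emph{Rigid reparametrizations and cohomology for horocycle flows}, Invent. Math. 88 (1987).
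\bibitem[R90]{R90} M. Ratner, \emph{On measure rigidity of unipotent subgroups of semisimple groups}, Acta Math. 165 (1990).
\bibitem[R91]{R91} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991).
\bibitem[Tan]{T} S. Tang, \emph{Rigidity of joinings for time-changes of unipotent flows on quotients of Lorentz groups}, arXiv:2107.03295.
\bibitem[Vee]{V} W. Veech, \emph{A criterion for a process to be prime}, Monatsh. Math. 94 (1982).
\bibitem[Wit]{W} D. Witte, \emph{Rigidity of some translations on homogeneous spaces}, Invent. Math. 81 (1985).
\end{thebibliography}
\end{document}
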